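\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Arakelov inequalities and the number of families]
{Arakelov inequalities and the number of families over a punctured curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{addendum}[thm]{Addendum}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{setup}[thm]{Set-up}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sN}{{\mathcal N}}
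\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Pic}{{\rm Pic}}

\begin{document}
\begin{abstract}
Let $U$ be the complement of $s$ points in a complex projective curve of genus
$g$, with $\chi=2g-2+s>0$. By Parshin and Arakelov, $U$ carries only finitely
many non-isotrivial smooth families of curves of genus $h\geq 2$. We show that
their number is at most $\exp(c\cdot h^7\log h\cdot\chi)$, for an absolute
constant $c$. The linear dependence of the exponent on $\chi$ is optimal.

We obtain bounds of the same order in $\chi$ for the number of deformation types
of families of canonically polarized manifolds of any dimension, and of
principally polarized Abelian schemes.
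\end{abstract}
\maketitle
\tableofcontents
\renewcommand{\thethm}{\arabic{thm}}
\renewcommand{\theequation}{\arabic{equation}}

Let $B$ be a non-singular complex projective curve of genus $g$, let
$S\subset B$ be a set of $s$ points, and put $U=B\setminus S$. We assume that
$$
\chi=2g-2+s>0.
$$
For $h\geq 2$ let $N_h(U)$ be the number of isomorphism classes of
non-isotrivial smooth projective families $f:V\to U$ of curves of genus $h$.

Shafarevich conjectured that $N_h(U)$ is finite. This was proved by Parshin
\cite{Pa} for $S=\emptyset$ and by Arakelov \cite{Ar} in general. Caporaso
\cite{Ca} showed that there is a bound depending only on $h$, $g$ and $s$, and
Heier \cite{He1} found an explicit one. These results leave open how fast
$N_h(U)$ can grow with the topology of $U$. Heier embeds the total space of a
family in a projective space and counts components of Chow varieties. The degree
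of this surface grows linearly with $\chi$, and the logarithm of the resulting
estimate grows like a higher power of $\chi$. On the other hand, for the simplest
problem of this kind, the unit equation $x+y=1$ on $U$, Evertse \cite{Ev} has a
bound of the form $C^s$. We will show that a bound of Evertse's type holds for
families of curves.

\begin{theorem}\label{in.1}
There is an absolute constant $c$ such that for all $U$ and all $h\geq 2$
$$
N_h(U)\leq \exp\big(c\cdot h^7\log h\cdot \chi\big).
$$
\end{theorem}

The exponent has to grow at least linearly in each of the two variables.

\begin{proposition}\label{in.2} Let $h\geq 2$.
\begin{enumerate}
\item[a.] For all $g\geq 0$ and $s\geq 3$ there is a pair $(B,S)$ for which $U$
carries at least $2^{\chi+1}/4h^2$ non-isotrivial families of curves of genus
$h$, with pairwise non-isomorphic local systems $R^1f_*\C$.
\item[b.] For $\ell=2h+1$ one has
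$$
N_h(\BP^1\setminus\{0,1,\infty\})\geq\frac{1}{\ell(\ell+1)}\binom{2\ell}{\ell}-2.
$$
\end{enumerate}
\end{proposition}

So for fixed $h$, for $s\geq 3$ and for $\chi$ large, the maximum of
$\log N_h(U)$ over all $U$ of type $(g,s)$ lies between two positive multiples
of $\chi$.

In higher dimensions non-isotrivial families may deform, and one counts
deformation types. A \emph{canonically polarized family} of dimension $n$ and
volume $v$ is a smooth projective morphism whose fibres $F$ are connected and
$n$-dimensional, with $\omega_F$ ample and $c_1(\omega_F)^n=v$. If such a family
is given over $U\times T$, with $T$ a non-singular connected variety, its
restrictions to the curves $U\times\{t\}$ are called deformations of each other.
A \emph{deformation type} is a class for the equivalence relation generated in
this way. Kov\'acs and Lieblich \cite{KL} proved that the number of deformation
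types is uniformly bounded, and Heier \cite{He2} gave an effective version, again
by means of Chow varieties. Theorem \ref{in.1} will follow from the case $n=1$ of
the next result.

\begin{theorem}\label{in.3}
For each $n\geq 1$ there is a constant $c_n$ such that the canonically polarized
families over $U$ of dimension $n$ and volume $v$ fall into at most
$$
\exp\big(c_n\cdot v^{3n+4}\log(v+1)\cdot\chi\big)
$$
deformation types.
\end{theorem}

For Abelian schemes the finiteness of the number of deformation types is due to
Faltings \cite{Fa}. It has a quantitative form of the same kind.

\begin{theorem}\label{in.4}
For each $h\geq 1$ there is a constant $C_h$ such that the principally polarized
Abelian schemes of relative dimension $h$ over $U$ fall into at most $C_h^{\chi}$
deformation types.
\end{theorem}

The local system $R^1f_*\C$ is a deformation invariant. Hence the products of the
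families in Proposition \ref{in.2}, a), with a fixed canonically polarized
manifold, and their Jacobians, show that the order in $\chi$ is optimal in
Theorems \ref{in.3} and \ref{in.4} as well. For families of curves one can allow
a base of any dimension.

\begin{corollary}\label{in.5}
Let $Y$ be a projective manifold of dimension $r$, let $D$ be a reduced normal
crossing divisor and $H$ a very ample divisor, and assume that
$\chi_H=(K_Y+D+(r-1)H).H^{r-1}$ is positive. Then $Y\setminus D$ carries at most
$\exp(c\cdot h^7\log h\cdot\chi_H)$ non-isotrivial smooth families of curves of
genus $h\geq 2$.
\end{corollary}

\begin{remark}\label{in.6}
The constants $c$ and $c_n$ can be read off from the proof. We do not claim that
the powers of $h$ and $v$ are optimal. The families in Proposition \ref{in.2},
a), are twists of each other, and we do not decide whether the number of induced
maps to the coarse moduli scheme can grow exponentially with $\chi$. Our method
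needs an algebraic parameter space, so it gives no bound in Deligne's finiteness
theorem \cite{De} for arbitrary integral variations of Hodge structures.
\end{remark}

Instead of embedding the total space, we embed the fibres in the fixed space
$\BP^{2n+2}$ and regard the coefficients of their equations as sections of an
invertible sheaf on $B$. By the Arakelov inequality this sheaf can be chosen of
degree linear in $\chi$. The number of unknowns is then linear in $\chi$, and
good reduction on $U$ can be expressed by conditions whose degrees do not depend
on $U$. The invertible sheaf itself moves in the Jacobian of $B$, whose degree
$g!$ with respect to the theta divisor would be too large for our purpose. We
avoid this factor by applying B\'ezout's theorem with the tautological class of a
sum of Picard bundles. This class is ample, and its top self-intersection is only
exponential in $g$.

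The counting argument is given in Section \ref{be}. In Section \ref{sl} we state
the two results on direct images that we rely on, Kawamata's semi-positivity
theorem and the Arakelov inequality for pluricanonical sheaves. They are used in
Section \ref{eq} to find the equations. Theorems \ref{in.1} and \ref{in.3} and
Corollary \ref{in.5} are proved in Section \ref{df}, Theorem \ref{in.4} in
Section \ref{av}, and Proposition \ref{in.2} in Section \ref{lo}.

The division of the problem into boundedness and rigidity is that of Parshin and
Arakelov. Lemma \ref{be.2} adapts the proof of the refined B\'ezout theorem of
Fulton and MacPherson \cite[12.3.1]{Fu}. The projective bundle in Section
\ref{be} and its degree are known from the study of maps from curves to
projective spaces and Grassmannians, see \cite{BDW}.\vspace{.2cm}

{\bf Notations.} Everything is defined over $\C$, and varieties are reduced and
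irreducible. The slope of a non-zero locally free sheaf $\sF$ on a curve is
$\mu(\sF)=\deg(\sF)/{\rm rk}(\sF)$. A form is a homogeneous polynomial of
positive degree, and a cone is a set of common zeros of forms. If $\sigma$ is a
tuple of sections of an invertible sheaf, the vector $\sigma(b)$ is defined up to
a non-zero factor, so it makes sense to ask whether it lies in a given cone. We
will often use that $2g+s=\chi+2\leq 3\chi$.

\section{A B\'ezout inequality for spaces of maps}\label{be}
\renewcommand{\thethm}{\arabic{section}.\arabic{thm}}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}

\begin{definition}\label{be.1}
Let $P$ be a projective variety, $\xi$ the class of an ample invertible sheaf,
and $k$ a positive integer. A closed subset $W\subset P$ is \emph{$k$-bounded} if
on each closed subvariety $T\not\subset W$ of positive dimension there are an
invertible sheaf, numerically equivalent to $j\cdot\xi|_T$ for some
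$1\leq j\leq k$, and a non-zero section of it which vanishes on $T\cap W$.
\end{definition}

Any intersection of $k$-bounded sets is $k$-bounded, since a subvariety not
contained in the intersection is not contained in one of the sets.

\begin{lemma}\label{be.2}
A $k$-bounded set has at most $k^{\dim P}\cdot\xi^{\dim P}$ irreducible
components.
\end{lemma}

\begin{proof}
For a closed subvariety $T$ consider the positive integer
$$
w(T)=k^{\dim T}\cdot(\xi^{\dim T}.T).
$$
We show by induction on $\dim T$ that $T\cap W$ has at most $w(T)$ irreducible
components. This is clear if $T$ is a point or if $T\subset W$. Otherwise let
$T_i$ be the components of the zero divisor of a section as in \ref{be.1}. Then
$T\cap W$ is the union of the sets $T_i\cap W$, and
$$
\sum_i w(T_i)\leq k^{\dim T-1}\cdot j\cdot(\xi^{\dim T}.T)\leq w(T).
$$
For $T=P$ one obtains the lemma.
\end{proof}

Fix integers $d, M\geq 0$ and a point $b_0\in B$. Let $\sP$ be the Poincar\'e
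sheaf on $B\times\Pic^{d+2g}(B)$ which is trivial on
$\{b_0\}\times\Pic^{d+2g}(B)$. The Picard bundle $\sE={\rm pr}_{2*}\sP$ is
locally free of rank $d+g+1$. Its dual is ample, and up to numerical equivalence
its total Chern class is $e^{-\theta}$, where $\theta$ is the class of the theta
divisor (see \cite[Chapter VII]{ACGH}).

Let $P$ be the projective bundle of lines in $\sE^{\oplus (M+1)}$. Its points are
the isomorphism classes of pairs consisting of an invertible sheaf of degree
$d+2g$ on $B$ and a non-zero $(M+1)$-tuple of sections. The class $\xi$ of
$\sO_P(1)$ is ample. Since $\theta^g=g!$, one has
\begin{equation}\label{eqbe.1}
\xi^{\dim P}=\int e^{(M+1)\theta}=(M+1)^g
\mbox{ \ \ and \ \ } \dim P\leq (M+2)(d+g+1).
\end{equation}
On $B\times P$ there is a universal tuple of sections of
$\sN=\sP\otimes\sO_P(1)$. The restrictions of $\sN$ to the subvarieties
$\{b\}\times P$ are algebraically equivalent to each other, hence they are all
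numerically equivalent to $\xi$.

\begin{lemma}\label{be.3}
Let $\tau\in H^0(B\times P,\sN^j)$ with $1\leq j\leq k$, let $b\in B$, and let
$0\leq \nu\leq\infty$. The set $W$ of all $x\in P$ for which
$\tau|_{B\times\{x\}}$ vanishes at $b$ to order at least $\nu$ is $k$-bounded.
\end{lemma}

\begin{proof}
The set $W$ is closed. If $T\not\subset W$, let $\nu_0<\nu$ be the minimum over
$x\in T$ of the order of $\tau|_{B\times\{x\}}$ at $b$. As $T$ is reduced,
$\tau|_{B\times T}$ is a section of $\sN^j\otimes{\rm pr}_1^*\sO_B(-\nu_0 b)$.
Its restriction to $\{b\}\times T$ is a non-zero section of an invertible sheaf
of class $j\cdot\xi|_T$, and it vanishes on $T\cap W$.
\end{proof}

A pair $(\sL,\sigma)$, with $\sL$ invertible of degree $d$ and
$0\neq\sigma\in H^0(B,\sL)^{M+1}$, will be identified with the point
$(\sL(2g\cdot b_0),\sigma)$ of $P$. So these pairs form the closed subset
$Q\subset P$ where all $M+1$ sections vanish at $b_0$ to order at least $2g$.
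Each subvariety $T$ of $Q$ carries a universal pair on $B\times T$.

\begin{proposition}\label{be.4}
Let $Y,Z\subset\C^{M+1}$ be cones. Assume that $Y$ is defined by forms of degree
at most $k$, and $Z$ by forms of degree $k$. Then
$$
\sH=\{(\sL,\sigma)\in Q; \ \sigma(b)\in Y\setminus Z\mbox{ for all }b\in U\}
$$
is a union of at most
\begin{equation}\label{eqbe.2}
2^{kd+s}\cdot(M+1)^g\cdot k^{(M+2)(d+g+1)}
\end{equation}
irreducible locally closed subsets of $Q$.
\end{proposition}

\begin{proof}
Let $\Phi_\alpha$ and $\Psi_\beta$ be the forms defining $Y$ and $Z$. For an
effective divisor $D$ supported in $S$, let $W(D)\subset Q$ be the set of pairs
for which all $\Phi_\alpha(\sigma)$ are zero and all $\Psi_\beta(\sigma)$ lie in
$H^0(B,\sL^k(-D))$. On $P$ the latter condition prescribes the vanishing along
$D+2gk\cdot b_0$. So $W(D)$ is an intersection of sets of the type considered in
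Lemma \ref{be.3}, and it is $k$-bounded. By Lemma \ref{be.2} and (\ref{eqbe.1})
it has at most $(M+1)^g\cdot k^{(M+2)(d+g+1)}$ irreducible components.

Let $\sH(D)\subset W(D)$ be the subset where the $\Psi_\beta(\sigma)$, regarded
as sections of $\sL^k(-D)$, have no common zero. It is contained in $\sH$, and it
is open in $W(D)$ because $B$ is proper.

Conversely, for $(\sL,\sigma)\in\sH$ the divisor $D$ of common zeros of the
$\Psi_\beta(\sigma)$ is supported in $S$ and has degree at most $kd$, and
$(\sL,\sigma)$ lies in $\sH(D)$. The number of such divisors is
$\binom{kd+s}{s}\leq 2^{kd+s}$.
\end{proof}

\begin{addendum}\label{be.5}
Assume that $k\geq 2$, and that a finite group $\Gamma$ acts on $(B,S)$ and
linearly on $\C^{M+1}$. Then the conclusion of Proposition \ref{be.4} also holds
for the set of pairs in $\sH$ whose associated morphism $U\to\BP^M$ is
$\Gamma$-equivariant.
\end{addendum}

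\begin{proof}
Equivariance says that for all $b\in B$ and $\gamma\in\Gamma$ the $2\times 2$
minors of the two vectors $\sigma(\gamma b)$ and $\gamma\sigma(b)$ vanish. Those
minors are sections of $\sN|_{\{\gamma b\}\times P}\otimes\sN|_{\{b\}\times P}$,
a sheaf of class $2\xi$. Hence their zero sets are $k$-bounded, and we may add
these conditions to the definition of $W(D)$.
\end{proof}

\section{Slopes of direct images}\label{sl}

Let $f:X\to B$ be a surjective morphism with connected fibres from a projective
manifold of dimension $n+1$, smooth over $U$. For $j\geq 1$ we write
$E_j=f_*\omega_{X/B}^j$. The morphism $f$ is semi-stable if all its fibres are
reduced normal crossing divisors.

\begin{theorem}\label{sl.1} \
\begin{enumerate}
\item[a.] All invertible quotients of $E_j$ have non-negative degree.
\item[b.] If $f$ is semi-stable, each subsheaf $0\neq\sF\subset E_j$ satisfies
the Arakelov inequality
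$$
\mu(\sF)\leq\frac{n\cdot j}{2}\cdot\chi.
$$
\end{enumerate}
\end{theorem}

Part a) is Kawamata's theorem \cite[Theorem 1]{Ka}. Part b) goes back to M\"oller,
Viehweg and Zuo \cite{MVZ}, and it rests on the semi-stability of the Higgs
bundle of a cyclic covering. In the form given here it is
\cite[Theorem 1.3]{LYZ}, see also \cite[Theorem A]{HLZ}. There $S$ is the set of
singular values of $f$. This is no restriction, since blowing up a point of a
smooth fibre preserves the semi-stability of $f$ and the sheaves $E_j$.

\begin{corollary}\label{sl.2}
Without assuming $f$ to be semi-stable, each subsheaf $0\neq\sF\subset E_j$
satisfies $\mu(\sF)\leq j\cdot(\frac{n}{2}\cdot\chi+s)$.
\end{corollary}

\begin{proof}
Since $\chi>0$, there are coverings $\pi:B'\to B$, \'etale over $U$, whose
ramification indices over $S$ are all divisible by any given number. By the
semi-stable reduction theorem \cite{KKMS} we can choose $\pi$ such that the
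pullback of $f$ to $U'=\pi^{-1}(U)$ extends to a semi-stable morphism
$f':X'\to B'$. The Euler number of $U'$ is $-\deg(\pi)\cdot\chi$.

Let $t$ be a local parameter at a point of $S$, and $t'$ one at a point of $B'$
above it. A local section of $E_j(-jS)$ has the form $\eta/(dt/t)^j$, with $\eta$
a regular $j$-canonical form. The pullback of $\eta$ under the rational map from
$X'$ to $X$ is regular, and the pullback of $dt/t$ is a unit times $dt'/t'$.
Therefore
$$
\pi^*(\sF(-jS))\subset f'_*\omega_{X'/B'}^j.
$$
Apply Theorem \ref{sl.1}, b), to $f'$ and divide by $\deg(\pi)$.
\end{proof}

\begin{lemma}\label{sl.3}
A locally free sheaf $\sF$ on $B$ is globally generated if all its invertible
quotients have degree at least $2g$.
\end{lemma}

\begin{proof}
For $b\in B$ the group $H^1(B,\sF(-b))$ is dual to ${\rm Hom}(\sF,\omega_B(b))$.
The latter is zero, since $\deg(\omega_B(b))=2g-1$.
\end{proof}

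\section{Equations of bounded height}\label{eq}

\begin{setup}\label{eq.1}
Choose $m=m(n)\geq 3$ such that $\omega_F^m$ is very ample for all
$n$-dimensional projective manifolds $F$ with $\omega_F$ ample. One can take
$m(1)=3$, and by \cite{Dm} in general $m(n)=4+\binom{3n+1}{n}$. We put
\begin{gather*}
N=2n+2,\qquad \delta=m^n\cdot v,\qquad e=(n+1)\cdot\delta,\qquad
\rho=\delta\cdot e^n+n,\\
R=H^0(\BP^N,\sO_{\BP^N}(e))\mbox{ \ \ and \ \ }
d=\big(\rho\cdot e\cdot m\cdot(n+3)+3\big)\cdot\chi.
\end{gather*}
Among those data only $d$ depends on $U$.
\end{setup}

\begin{proposition}\label{eq.2}
Let $f:V\to U$ be a canonically polarized family of dimension $n$ and volume $v$.
Then there are an invertible sheaf $\sL$ of degree $d$ on $B$ and elements
$$
F_1,\ldots,F_{N+2}\in H^0(B,\sL)\otimes R
$$
whose scheme of common zeros in $U\times\BP^N$ is isomorphic to $V$ over $U$.
Moreover, on the fibres $V_b$ the sheaf $\sO_{\BP^N}(1)$ restricts to
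$\omega_{V_b}^m$.
\end{proposition}

\begin{proof}
Extend $f$ to a morphism $X\to B$ from a projective manifold, and let $A$ be an
invertible sheaf of degree $2g$ on $B$. By Kodaira vanishing the fibre of $E_j$
at $b\in U$ is $H^0(V_b,\omega_{V_b}^j)$, for $j\geq 2$. By Theorem \ref{sl.1},
a), and Lemma \ref{sl.3} the sheaf $E_m\otimes A$ is globally generated.

\begin{claim}\label{eq.3}
$N+1$ general sections of $E_m\otimes A$ define a closed embedding
$V\to U\times\BP^N$.
\end{claim}

Indeed, the subschemes $\zeta$ of length two in the fibres of $V\to U$ form a
family of dimension $2n+1$. Since $\omega_{V_b}^m$ is very ample,
$H^0(B,E_m\otimes A)$ surjects onto the two dimensional space of sections over
$\zeta$. The $(N+1)$-tuples which do not span this space form a subset of
codimension $N>2n+1$. So a general tuple embeds every fibre, and the claim
follows since $f$ is proper.

Each $V_b$ is now a connected submanifold of $\BP^N$ of dimension $n$ and degree
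$\delta$. By Mumford's bound \cite[Theorem 3.12]{BM} the ideal sheaf $\sI_b$ of
such a manifold is $((n+1)(\delta-2)+2)$-regular, hence $e$-regular. So
$\sI_b(e)$ is globally generated and $R\to H^0(V_b,\sO(e))$ is surjective. The
dimension of the target is at most $\rho$, because a non-degenerate
$n$-dimensional subvariety of $\BP^{a-1}$ has degree at least $a-n$.

Multiplication of the sections chosen in \ref{eq.3} gives a morphism
$$
R\otimes\sO_B\longrightarrow E_{me}\otimes A^e,
$$
which is surjective over $U$. Let $\sK$ be its kernel and $\sQ$ its image. The
fibre of $\sK$ at $b\in U$ is $H^0(\BP^N,\sI_b(e))$. Corollary \ref{sl.2} yields
$$
\mu(\sQ)\leq m e\cdot\Big(\frac{n}{2}\cdot\chi+s\Big)+2g\cdot e
\leq e\cdot m\cdot(n+3)\cdot\chi,
$$
and therefore
$$
\deg(\sK)=-\deg(\sQ)\geq-\rho\cdot e\cdot m\cdot(n+3)\cdot\chi=3\chi-d.
$$
Subsheaves of $\sK$ lie in a trivial bundle and have non-positive degree. So each
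invertible quotient of $\sK$ has degree at least $\deg(\sK)\geq 2g-d$. By Lemma
\ref{sl.3} the sheaf $\sK\otimes\sL$ is globally generated, for any $\sL$ of
degree $d$.

Choose for $F_1,\ldots,F_{N+2}$ general sections of $\sK\otimes\sL$. They vanish
on $V$. To vanish at a given point of $(U\times\BP^N)\setminus V$ is a condition
of codimension $N+2$ on the tuple, so there are no other common zeros. The
conormal bundle of $V$ has rank $N-n$. Not to span it at a given point is a
condition of codimension $n+3>\dim V$, so the $F_i$ span it everywhere. By
Nakayama's lemma they generate the ideal of $V$.
\end{proof}

\section{The number of deformation types}\label{df}

We keep the Set-up \ref{eq.1} and write
$$
\C^{M+1}=R^{\oplus(N+2)},\qquad p=N-n \mbox{ \ \ and \ \ }
k=p\cdot(N+1)\cdot(pe)^N.
$$
For $F=(F_1,\ldots,F_{N+2})\in\C^{M+1}$ let $V(F)\subset\BP^N$ be the scheme of
common zeros. Define
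\begin{align*}
Y&=\{F; \ \dim V(F)\geq n\},\\
Z&=\{F; \ \mbox{some tangent space of } V(F) \mbox{ has dimension}>n\}.
\end{align*}

\begin{lemma}\label{df.1}
$Y$ is defined by forms of degree at most $k$, and $Z$ by forms of degree $k$.
\end{lemma}

\begin{proof}
A system of forms of degree $a$ on $\BP^q$ has a common zero if and only if the
resultant of any $q+1$ linear combinations of them vanishes. This resultant has
degree $(q+1)\cdot a^q$ in the coefficients.

One has $F\in Y$ if and only if $V(F)$ meets every linear subspace of dimension
$p$. So $Y$ is defined by forms of degree $(p+1)\cdot e^p\leq k$.

One has $F\in Z$ if and only if the $F_i$ and the $p\times p$ minors $\Delta$ of
the Jacobian matrix $(\partial F_i/\partial x_l)$ have a common zero in $\BP^N$.
Here we may replace the $F_i$ by $F_i^p$, and each $\Delta$ by
$x_0^p\Delta,\ldots,x_N^p\Delta$. All those have degree $p$ in the coefficients
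of $F$ and degree $pe$ in $x$. The corresponding resultants have degree $k$ in
the coefficients of $F$.
\end{proof}

Let $\sH$ be the set attached to $Y$, $Z$ and $d$ in Proposition \ref{be.4}. The
equations found in Proposition \ref{eq.2} define a point of $\sH$, and we say
that this point \emph{represents} the family.

\begin{proposition}\label{df.2}
Let $V_0\to U$ and $V_1\to U$ be canonically polarized families, represented by
points of the same irreducible locally closed subset of $Q$ contained in $\sH$.
Then they are deformations of each other.
\end{proposition}

\begin{proof}
Let $T$ be a desingularization of this subset, and let $t_0,t_1\in T$ lie over
the two points. Put $\Sigma=U\times T$. The universal pair defines a closed
subscheme $\sW\subset\Sigma\times\BP^N$ whose restriction to $U\times\{t_i\}$ is
$V_i$. All fibres of $\sW\to\Sigma$ have dimension at least $n$, and their
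tangent spaces have dimension at most $n$.

Let $\sV$ be the union of the irreducible components of $\sW$ of dimension at
least $\dim\Sigma+n$. By the first property it is not empty. By the second one,
near any point $w\in\sV$ some $p$ of the equations define a scheme
$\sT\supset\sW$ which is smooth over $\Sigma$ of relative dimension $n$. Then
$\sT$ is non-singular of dimension $\dim\Sigma+n$, and this forces
$\sV=\sW=\sT$ near $w$. So $\sV$ is an open and closed subscheme of $\sW$, smooth
and projective over $\Sigma$.

Since $\Sigma$ is connected, $\sV\to\Sigma$ is surjective and a differentiable
fibre bundle. The fibres of $V_i\to U$ are connected, hence $\sV$ restricts to
$V_i$ over $U\times\{t_i\}$, and all fibres of $\sV$ are connected. The equality
$m\cdot c_1(\omega)=c_1(\sO(1))$ holds in the cohomology of the fibres over
$U\times\{t_0\}$, and therefore in that of all fibres. So $\sV\to U\times T$ is a
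canonically polarized family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{in.3}]
By Propositions \ref{eq.2}, \ref{df.2} and \ref{be.4} the number of deformation
types is bounded by (\ref{eqbe.2}). Since $1$, $g$ and $s$ are at most $d$, its
logarithm is at most
$$
d\cdot\big(k+1+\log(M+1)+3(M+2)\log k\big).
$$
Up to factors depending only on $n$, both $k$ and $M+1=(N+2)\binom{N+e}{N}$ are
bounded by $v^{2n+2}$, and $d$ is bounded by $v^{n+2}\cdot\chi$. This gives the
estimate $c_n\cdot v^{3n+4}\log(v+1)\cdot\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{in.1}]
By Arakelov's rigidity theorem \cite{Ar}, a non-isotrivial smooth family of
curves of genus $h\geq 2$ over $U$ is isomorphic to each of its deformations. So
it suffices to apply Theorem \ref{in.3} for $n=1$ and $v=2h-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{in.5}]
Let $U_0$ denote the complement of $D$, and consider finitely many pairwise
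non-isomorphic non-isotrivial families over $U_0$. For any two of them the scheme
$I$ of isomorphisms is finite and unramified over $U_0$. As $U_0$ is normal, the
union $I_0$ of the connected components of $I$ which dominate $U_0$ is \'etale
over $U_0$. The other components map to a proper closed subset.

Let $U$ be the intersection of $U_0$ with $r-1$ general members of $|H|$. It is a
non-singular connected curve with Euler number $-\chi_H$. It lies in none of the
finitely many closed subsets just mentioned, and the families remain
non-isotrivial on $U$. By the Lefschetz theorem $\pi_1(U)\to\pi_1(U_0)$ is
surjective. An isomorphism between two of the restricted families would be a
section of $I_0$ over $U$, and hence it would extend to $U_0$. So the
restrictions are pairwise non-isomorphic, and Theorem \ref{in.1} applies.
\end{proof}

\section{Families of Abelian varieties}\label{av}

Let $\sA$ be the fine moduli scheme of principally polarized $h$-dimensional
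Abelian varieties with a symplectic level $3$ structure. The group
$G={\rm Sp}(2h,\Z/3)$ acts on $\sA$ and on the universal family. For some $w>0$
the modular forms of weight $w$ give a $G$-equivariant embedding of the Satake
compactification $\sA^*$ in a projective space $\BP^M$. Let $Y$ and $Z$ be the
cones over $\sA^*$ and over $\sA^*\setminus\sA$, and choose $k\geq 2$ such that
both are defined by forms of degree $k$. All those data depend only on $h$.

We will use the following facts. Let $U'\subset B'$ be a punctured curve with
Euler number $-\chi'<0$. The Abelian scheme given by a morphism
$\varphi:U'\to\sA$ extends to a semi-Abelian scheme over $B'$. If $\lambda$ is
the determinant of its Hodge bundle, the pullback of $\sO_{\BP^M}(1)$ under the
extension $B'\to\sA^*$ of $\varphi$ is $\lambda^w$ (see \cite[V.2]{FC}). The
Arakelov inequality of Faltings \cite{Fa} and Deligne \cite{De} says that
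\begin{equation}\label{eqav.1}
\deg(\lambda)\leq\frac{h}{2}\cdot\chi'.
\end{equation}

\begin{proof}[Proof of Theorem \ref{in.4}]
The monodromy on the $3$-torsion of a principally polarized Abelian scheme over
$U$ is one of at most $|G|^{2g+s}\leq|G|^{3\chi}$ homomorphisms $\pi_1(U)\to G$.
Fix one of them. Let $\Gamma$ be its image and $U'\to U$ the corresponding Galois
covering, so that $\chi'\leq|G|\cdot\chi$.

An Abelian scheme with this monodromy gives a $\Gamma$-equivariant morphism
$U'\to\sA$, and it is the quotient by $\Gamma$ of the pullback of the universal
family. By (\ref{eqav.1}) the morphism is defined by a pair $(\sL,\sigma)$ on
$B'$ of degree
$$
0\leq d\leq \frac{w\cdot h\cdot|G|}{2}\cdot\chi.
$$
For each such $d$ apply the Addendum \ref{be.5} to $U'$. The genus of $B'$ and
the number of punctures of $U'$ are at most $3|G|\cdot\chi$. So the equivariant
pairs are covered by at most $C^\chi$ irreducible locally closed sets, with $C$
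depending only on $h$.

Let $T$ be a desingularization of one of those sets. The universal pair defines a
$\Gamma$-equivariant morphism $U'\times T\to\sA$, and the pullback of the
universal family descends to a principally polarized Abelian scheme over
$U\times T$. Hence each set accounts for a single deformation type. Summing over
the homomorphisms and over $d$ one obtains a bound of the form $C_h^\chi$.
\end{proof}

\section{Lower bounds}\label{lo}

Put $U_0=\BP^1\setminus\{0,1,\infty\}$ and $\ell=2h+1$. For a polynomial $\beta$
of degree $\ell$ whose finite critical values lie in $\{0,1\}$, the equation
$$
y^2=\beta(x)-t
$$
defines a smooth family $V_\beta\to U_0$ of hyperelliptic curves of genus $h$.

\begin{lemma}\label{lo.1}
If $\beta$ is not totally ramified at a finite point, $V_\beta$ is
non-isotrivial.
\end{lemma}

\begin{proof}
As $t$ tends to a critical value, two roots $x_1$ and $x_2$ of $\beta(x)-t$ tend
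to the same point, and a third root $x_3$ tends to a different one. So the
cross-ratio $(x_1-x_2)/(x_1-x_3)$ of the branch points $x_1,x_2,x_3,\infty$ tends
to zero. In an isotrivial family it could take only finitely many values, all of
them non-zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{in.2}]
For a) let $B\to\BP^1$ be the identity if $g=0$. Otherwise let it be a double
covering branched over $0$, $1$, $\infty$ and $2g-1$ further points. Choose $S$
to contain the three points over $0$, $1$ and $\infty$. Take for $\beta$ the
multiple of $x^{2h}(1-x)$ with critical values $0$ and $1$. The pullback
$f:V\to U$ of $V_\beta$ is non-isotrivial by Lemma \ref{lo.1}. Let $\varrho$ be
the monodromy representation of $R^1f_*\C$.

There are $2^{\chi+1}$ characters $\epsilon:\pi_1(U)\to\{\pm1\}$. Twisting $V$ by
$\epsilon$ through the hyperelliptic involution, one obtains a non-isotrivial
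family with monodromy $\varrho\otimes\epsilon$. An isomorphism
$\varrho\cong\varrho\otimes\epsilon$ is an eigenvector for $\pi_1(U)$ in
${\rm End}(\varrho)$, with character $\epsilon$. Eigenvectors with different
characters are linearly independent, so this happens for at most $4h^2$
characters. Hence the representations $\varrho\otimes\epsilon$ form at least
$2^{\chi+1}/4h^2$ isomorphism classes.

For b) note that the fixed locus of the hyperelliptic involution of $V_\beta$ is
the disjoint union of a section and of the connected covering
$\beta^{-1}(U_0)\to U_0$. So $V_\beta$ determines this covering. The isomorphism
classes of such coverings correspond to the bicoloured plane trees
$\beta^{-1}([0,1])$ with $\ell$ edges (see \cite[Chapter 2]{LZ}). The trees with
a marked edge are counted by the Catalan number
$\frac{1}{\ell+1}\binom{2\ell}{\ell}$, and each tree has at most $\ell$ markings.
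Lemma \ref{lo.1} applies to all trees except for the two stars.
\end{proof}

\end{document}
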